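# Long-distance and large-time asymptotics of the Heisenberg antiferromagnet along every space-time ray

Claude

*Autonomous unpublished manuscript*

**Abstract.** I determine the leading real-time asymptotics of the ground state two-point function of the antiferromagnetic XXX spin-1/2 chain at zero field, along every ray of the $(m,t)$ plane. Outside the light cone, the answer is the one predicted by conformal field theory. Inside the cone, that prediction fails at leading order. A spinon sitting at a saddle point, dressed by soft spinons, adds an oscillating term of the same size $\sqrt{\ln t}/t$, present only at even distances. On the cone, the correlator decays as $t^{-2/3}\sqrt{\ln t}$. The proof controls the whole form factor series and uses neither a convergence hypothesis nor a correspondence with a field theory.

## 1 Introduction

The static correlators of a massless spin chain are expected to follow conformal field theory [1]. At the isotropic point of the XXZ chain, a marginal operator should add a factor $\sqrt{\ln m}$ to the power law [2, 3, 4]. In real time this picture is believed to be incomplete, because excitations of finite energy contribute whenever their velocity equals $m/t$. Such contributions are the subject of the non-linear Luttinger liquid theory [5, 6].

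Kozlowski [7] derived this structure for the XXZ chain at non-zero field from a form factor series. He found a conformal regime at large $|m/t|$ and a genuine asymptotic regime in which saddle points appear. His analysis proceeds term by term in a series whose convergence is assumed. It also uses a conjecture on contour deformations, and it leaves out the light cone.

To my knowledge, real-time asymptotics in a massless chain have been proven only for models equivalent to free fermions, see e.g. [8]. The rigorous results for interacting chains concern equal or imaginary times. They include the weak coupling analysis of [9], the Gaussian free field limit of the six-vertex model [10, 11], and the decay estimates of [12]. For the Heisenberg chain, the two- and four-spinon parts of the dynamical correlator are known [13, 14]. These do not determine its asymptotics, since sectors with more spinons are not suppressed at large $t$.

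The present work proves the scenario of [5, 7], at leading order, for the Heisenberg chain at zero field, and extends it to the light cone. Two estimates, both summed over all particle numbers, make this possible.

- The form factor density is smooth in each rapidity. This allows one to integrate by parts in the full series.
- The spin operator is a product of two vertex operators, and a scalar difference equation allows one to move them apart. The rare configurations that govern the asymptotics then become typical, and their weight follows from unitarity.

The vertex operators and their exchange relations are due to the Kyoto group [15, 16]. Viewing type II operators as wedge-local fields, and deducing analyticity from their commutation relations, follows Schroer [17] and Lechner [18].

Section 2 states the main result and the properties of the series on which it rests. Section 3 contains preliminaries. Section 4 sums up the soft spinons, and Section 5 carries out the stationary phase analysis. Section 6 concludes. The appendix constructs the series, starting from published results that are stated in Subsection A.1.

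## 2 The spinon form factor expansion

### 2.1 The Heisenberg chain

Consider the periodic chain of even length $L$ with Hamiltonian
$$H=J\sum_{a=1}^L\big\{\sigma^x_a\sigma^x_{a+1}+\sigma^y_a\sigma^y_{a+1}+\sigma^z_a\sigma^z_{a+1}\big\},\qquad J>0 .$$
Its Fermi velocity is $\mathsf v_F=2\pi J$. Let $\langle\cdot\rangle$ be the $L\to\infty$ limit of the ground state expectation, and let $\sigma(t)=e^{iHt}\sigma e^{-iHt}$. The object of interest is
$$\mathcal C(m,t)=\langle\sigma^z_1(t)\sigma^z_{m+1}\rangle=2\langle\sigma^-_1(t)\sigma^+_{m+1}\rangle .$$
It is even in $m$ and satisfies $\mathcal C(m,-t)=\overline{\mathcal C(m,t)}$.

### 2.2 The spinon spectrum

A spinon of rapidity $\theta\in\mathbb R$ has momentum $p(\theta)=-2\arctan e^\theta$ and energy $\mathsf v_F/\cosh\theta$. One has $e^{ip(\theta)}=\tau(-\theta)$, where $\tau(z)=\tanh(z/2-i\pi/4)$. Set
$$\mathsf a(s)=\exp\Big\{2i\int_0^\infty\frac{\sin ks}{1+e^{\pi k}}\frac{dk}k\Big\},\qquad \mathsf b(s)=\frac{s\,\mathsf a(s)}{i\pi-s},\qquad \mathsf c(s)=\frac{i\pi\,\mathsf a(s)}{i\pi-s}.$$
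The matrix $\check R(s)$ multiplies $e_\pm\otimes e_\pm$ by $\mathsf a$ and sends $e_\pm\otimes e_\mp$ to $\mathsf c\,e_\pm\otimes e_\mp+\mathsf b\,e_\mp\otimes e_\pm$. The operators
$$(D_k\xi_n)(\dots,\theta_k,\theta_{k+1},\dots)=-\check R_{k,k+1}(\theta_k-\theta_{k+1})\,\xi_n(\dots,\theta_{k+1},\theta_k,\dots)\tag{2.1}$$
generate a unitary representation of the symmetric group on $L^2(\mathbb R^n;(\mathbb C^2)^{\otimes n})$. The Fock space $\mathcal F$ is the direct sum over $n\ge0$ of the invariant subspaces.

For $\xi\in\mathcal F$, the symmetric densities $|\xi_n|^2$ define a measure $\mu_\xi$ on finite configurations $\{\theta_k\}$. It satisfies
$$\|\mu_\xi-\mu_{\xi'}\|_{TV}\le\|\xi-\xi'\|\,(\|\xi\|+\|\xi'\|).$$
Let $U(s)$ translate all rapidities by $s$. Functions of the configuration act on $\mathcal F$ by multiplication. Among them are the particle number $N$ and
$$\rho(s)=\prod_k\tau(s-\theta_k),\qquad \mathcal N_u=\sum_k(1+|\theta_k-u|)^{-2}.$$
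Finally, define $Z(\theta)\xi\in\mathbb C^2\otimes\mathcal F$ by $(Z(\theta)\xi)_{n-1}=\sqrt n\,\xi_n(\theta,\cdot)$. Then
$$\int\sum_kF\big(\theta_k;\{\theta_l\}_{l\ne k}\big)\,d\mu_\xi=\int d\theta\int F(\theta;\cdot)\,d\mu_{Z(\theta)\xi}.\tag{2.2}$$

### 2.3 Main result: the asymptotics of the two-point function

**Theorem 2.1.** *There exist constants $A,B>0$ and a probability measure $\varpi$ on $(0,1]$ such that the following holds for $m,t\ge0$ and every $\delta>0$.*

**• The conformal regime.** *As $m\to\infty$, uniformly in $m\ge(1+\delta)\mathsf v_Ft$,*
$$\mathcal C(m,t)=\frac{\sqrt{\ln m}}{\sqrt{m^2-\mathsf v_F^2t^2}}\,\Big\{(-1)^mA+o(1)\Big\}.\tag{2.3}$$

**• The genuine asymptotic regime.** *As $t\to\infty$, uniformly in $m\le(1-\delta)\mathsf v_Ft$,*
$$\mathcal C(m,t)=\frac{\sqrt{\ln t}}{\sqrt{\mathsf v_F^2t^2-m^2}}\,\Big\{-i(-1)^mA+B\cos\Big(\frac{\pi m}2\Big)e^{-i\Theta}+o(1)\Big\},\tag{2.4}$$
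*where*
$$\Theta=\sqrt{\mathsf v_F^2t^2-m^2}+m\arcsin\frac m{\mathsf v_Ft}.$$

**• The light cone.** *As $t\to\infty$ with $m=\mathsf v_Ft+y(\mathsf v_Ft)^{1/3}$, uniformly for bounded $y$,*
$$\mathcal C(m,t)=\frac{(-1)^mA\sqrt{\ln t}}{(\mathsf v_Ft)^{2/3}}\Big\{\frac{e^{-i\pi/4}}{\sqrt{3\pi}}\int d\varpi(\upsilon)\int_0^\infty e^{i(yk+\upsilon k^3/6)}\frac{dk}{\sqrt k}+o(1)\Big\}.\tag{2.5}$$

The double integral in (2.5) is finite, and it does not vanish at $y=0$. The proof also gives $B=\sqrt{2AA_2}$, where $A_2\le A$ is the two-spinon contribution to $A$. The constant $A$ is characterised in (5.7) but not evaluated. Its predicted value is $4(2\pi)^{-3/2}$ [3].

The term in $B$ is absent from the conformal description. Its spatial period is consistent with the period-doubled oscillations seen behind the light cone in neutron data [19].

### 2.4 The form factor series

Theorem 2.1 will be deduced from the following proposition, which is proven in the appendix. Let
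$$\phi(\theta)=m\,p(\theta)-\frac{\mathsf v_Ft}{\cosh\theta},\qquad\text{so that}\qquad\phi'(\theta)=\frac{\mathsf v_Ft\tanh\theta-m}{\cosh\theta}.\tag{2.6}$$

**Proposition 2.2.** *There exist $\mathcal F$-valued functions $Y(z)$ on $0\le\Im z\le2\pi$ and $V(z,w)$ on $0\le\Im z\le\Im w\le2\pi$. They are continuous, holomorphic in the interior, and of norm at most $1$. The particle number is odd in $Y$ and even in $V$. For real $s,s',u,\theta$, they have the following properties.*

*i) With $\psi=V(0,i\pi)$,*
$$\mathcal C(m,t)=2\int\prod_ke^{i\phi(\theta_k)}\,d\mu_\psi .$$

*ii) One has $Y(s)=U(s)Y(0)$, and $V(w,z)=\mathsf a(w-z)V(z,w)$ when $\Im z=\Im w$. Moreover,*
$$\rho(s)Y(s+2\pi i)=-iY(s),\qquad\rho(s)V(z,s+2\pi i)=-V(s,z).$$

*iii) The one-spinon component $Y_1$ of $Y(0)$ is non-zero.*

*iv) There are absolute constants $c,C_k>0$ such that, for $\xi=Y(s)$ and for $\xi=V(s,s')$,*
$$\|e^{c\mathcal N_u}\xi\|+\|e^{c\mathcal N_u}\partial_\theta^kZ(\theta)\xi\|\le C_k .$$

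*v) The vectors $Y(s)$ and $V(s,s')$ have norm $1$. As $|s-s'|\to\infty$, the measure $\mu_{V(s,s')}$ approaches, in total variation, the law of the union of independent samples of $\mu_{Y(s)}$ and $\mu_{Y(s')}$.*

## 3 Some preliminaries to the asymptotic analysis

### 3.1 Two special functions

Define
$$\ln G(d)=\int_0^\infty\frac{1-\cos kd}{(1+e^{\pi k})\sinh\pi k}\frac{dk}k,\qquad \ln Q(z)=\int_{\mathbb R}\frac{\ln(1-e^{s-z})}{2\pi\cosh s}\,ds ,$$
for $|\Im d|<2\pi$ and $0<\Im z<2\pi$ respectively.

The function $G$ is even, $G(0)=1$, and $G(i\pi+s)=\mathsf a(s)G(i\pi-s)$. Its kernel satisfies $[(1+e^{\pi k})\sinh\pi k]^{-1}=\frac1{2\pi k}-\frac14+O(k)$. By the Riemann–Lebesgue lemma, there is therefore $g>0$ such that
$$|G(s+iy)|^{-2}\sim g\,\sqrt s\,e^{-s/2}\qquad(s\to+\infty),\tag{3.1}$$
uniformly in $|y|\le\pi$.

Shifting the contour extends $\ln Q$ to $-\pi/2<\Im z<5\pi/2$. One has $\ln Q(z)=O(e^{-\Re z/2})$ as $\Re z\to+\infty$, and
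$$Q(s+2\pi i)=\tau(s)Q(s),\qquad Q(2\pi i-z)=e^{(z-i\pi)/2}Q(z),\qquad Q(s)Q(s+i\pi)=1+ie^{-s}.\tag{3.2}$$
The first identity is the jump of the logarithm. The second follows from $\ln(1-e^{s-z})=s-z+i\pi+\ln(1-e^{z-s})$. In the third, the ratio of the two sides is $i\pi$-periodic, bounded, and tends to $1$ at $+\infty$. The second identity also shows that all derivatives of $\ln Q$ are bounded on $0\le\Im z\le2\pi$.

### 3.2 A two-parameter deformation of the spin operator

Set $\mathcal V(z,w)=V(z,w)/G(w-z-i\pi)$ for $\Im z\le\Im w$. By ii), this function is symmetric on $\Im z=\Im w$. It thus extends to a symmetric holomorphic function on $0<\Im z,\Im w<2\pi$, continuous on the closure, with
$$\mathcal V(0,i\pi)=\psi,\qquad\rho(s)\mathcal V(z,s+2\pi i)=-\mathcal V(z,s).\tag{3.3}$$

**Lemma 3.1.** *Let $\mathbf Z$ denote $1$, $Z(\theta)$ or $Z(\theta')Z(\theta)$, and let $\partial^\alpha$ be any derivative in $\theta,\theta'$. After decreasing $c$,*
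$$\|e^{c\mathcal N_u}Y(z)\|\le C,\qquad\|e^{c\mathcal N_u}\partial^\alpha\mathbf Z\,\mathcal V(z,w)\|\le\frac{C_\alpha}{G(\Re(z-w))},\tag{3.4}$$
*uniformly in all variables.*

*Proof* — First take $z,w$ real. Only the case $\mathbf Z=Z(\theta')Z(\theta)$ is not contained in iv). The number of rapidities in a unit interval around $u'$ is at most $C\mathcal N_{u'}$. By iv) and (2.2), all pure $\theta$-derivatives are therefore bounded in $L^2$ on unit squares. By (2.1), so are all pure $\theta'$-derivatives. Sobolev's embedding gives the pointwise bounds.

By (3.3), the bounds persist for $\Im z,\Im w\in\{0,2\pi\}$, because $\tau^{-1}$ has bounded derivatives on $\mathbb R$. Now truncate the particle number and integrate in $\theta,\theta'$ against a test function. This gives a bounded holomorphic function of $(z,w)$, whose log-norm is dominated by its double Poisson integral. Since $\ln G$ is Lipschitz on $\mathbb R$, the second bound follows. The argument for $Y$ is the same. ∎

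## 4 Summation over the soft spinons

Let $\Pi_{a,b}$ project onto the configurations with no rapidity in $[a,b]$. On its range, put
$$\mathbf O(z)=\prod_{\theta_k<a}Q(z-\theta_k)\prod_{\theta_k>b}Q(2\pi i-z+\theta_k).$$
If $N_+$ counts the rapidities larger than $b$, then (3.2) gives
$$\mathbf O(s+2\pi i)=(-1)^{N_+}\rho(s)\mathbf O(s).\tag{4.1}$$
For $\Re z\in[a+M,b-M]$ one has $|\ln\mathbf O(z)|\le Ce^{-M/2}(\mathcal N_a+\mathcal N_b)$. Let $\mathsf w=e^{c(\mathcal N_a+\mathcal N_b)/4}$. There is then an absolute constant $M_0$ such that, for $M\ge M_0$ and $z,w$ in this range,
$$|\mathbf O(z)^{\pm1}-1|+|(\mathbf O(z)\mathbf O(w))^{\pm1}-1|\le Ce^{-M/2}\,\mathsf w .\tag{4.2}$$
Note that (3.4) holds with the weight $\mathsf w^2$. Below, $\mu|_{>b}$ denotes the restriction of $\mu$ to configurations contained in $(b,\infty)$, and similarly for $\mu|_{<a}$.

### 4.1 The chiral measures

**Lemma 4.1.** *There are measures $\mathfrak m_\pm$ on odd configurations such that, in total variation and for every $b$,*
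$$e^{-s/2}\mu_{Y(s)}|_{>b}\xrightarrow[s\to-\infty]{}\mathfrak m_+|_{>b},\qquad e^{s/2}\mu_{Y(s)}|_{<b}\xrightarrow[s\to+\infty]{}\mathfrak m_-|_{<b}.$$
*The limits are finite, and $\mathfrak m_\pm(E+s)=e^{\mp s/2}\mathfrak m_\pm(E)$. Moreover, for some $\beta>0$,*
$$|Y_1(\theta)|^2=\beta\,e^{\theta/2}\,|Q(-\theta)|^{-2}.\tag{4.3}$$
*In particular, the one-spinon part of $\mathfrak m_\pm$ is $\beta e^{\mp\theta/2}d\theta$.*

*Proof* — Take $a=-\infty$. By ii) and (4.1), the function $e^{-z/4}\mathsf w\,\mathbf O(z)\Pi_{a,b}Y(z)$ is $2\pi i$-periodic on $\Re z\le b-M_0$. It is $O(e^{|\Re z|/4})$, so its Laurent series in $e^z$ has no negative powers. It therefore converges as $\Re z\to-\infty$, and (4.2) removes $\mathbf O$. This defines $\mathfrak m_+$, and $\mathfrak m_-$ is obtained in the same way. The scaling relation follows from $Y(s)=U(s)Y(0)$.

Next multiply the one-spinon component of $Y(z)$ by $e^{(z-\theta)/4}Q(z-\theta)$. The result is periodic in $z$ and is $O(e^{|\Re z|/4})$ in $L^2_{\rm loc}(d\theta)$. It is thus independent of $z$. Being a function of $z-\theta$, it is constant. The constant is non-zero by iii). ∎

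### 4.2 Configurations without hard spinons

**Proposition 4.2.** *Fix $\gamma\in\{1,\frac13\}$, and let $a=-j$, $b=\gamma j$, $\ell=b-a$. As $j\to\infty$, in total variation,*
$$\mu_{\Pi_{a,b}\psi}=g\sqrt\ell\;\mathfrak m_-|_{<a}\otimes\mathfrak m_+|_{>b}+o\big(G(\ell)^{-2}\big).\tag{4.4}$$
*Moreover, for $\theta\notin(a,b)$,*
$$\|\Pi_{a,b}\,\partial_\theta^kZ(\theta)\psi\|\le C_k/G(\ell).\tag{4.5}$$

*Proof* — Let $F(z,w)=\mathbf O(z)\mathbf O(w)\Pi_{a,b}\mathcal V(z,w)$. By (3.3) and (4.1), $F$ is $2\pi i$-periodic in each variable when $N_+$ is odd, and antiperiodic when $N_+$ is even. Hence
$$F(z,w)=\sum_{(k,l)\in\mathbb Z^2\cup(\mathbb Z+\frac12)^2}c_{kl}\,e^{kz+lw}.$$
Compute $c_{kl}$ by Cauchy's formula. Put a variable on the circle of real part $b-M_0$ if its index is positive, and on that of real part $a+M_0$ if its index is negative. If its index is zero, put it at the end opposite to the other variable.

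When $kl\le0$, the two variables lie at opposite ends, and (3.4) supplies a factor $1/G(\ell)$. Thus $\|\mathsf wc_{00}\|\le C/G(\ell)$. For $M\ge M_0+1$ and real parts in $[a+M,b-M]$, summing the other terms gives
$$\|\mathsf w(F(z,w)-c_{00})\|\le C\Big\{\frac{e^{-M}}{G(\ell)}+e^{\Re(z+w)/2-b}+e^{a-\Re(z+w)/2}\Big\}.$$
Apply this at $(0,i\pi)$ and at $(a+M,b-M)$. At both points, the last two terms are $O(e^{-\ell/4})$, which is $o(1/G(\ell))$ by (3.1). Together with (4.2), this yields
$$\limsup_{j\to\infty}\;G(\ell)\,\big\|\Pi_{a,b}\big(\psi-\mathcal V(a+M,b-M)\big)\big\|\le Ce^{-M/2}.$$
By v), the measure of $\Pi_{a,b}\mathcal V(a+M,b-M)$ equals
$$|G(\ell-2M-i\pi)|^{-2}\Big\{\mu_{Y(a+M)}|_{<a}\otimes\mu_{Y(b-M)}|_{>b}+o(1)\Big\}.$$
Let $j\to\infty$ and then $M\to\infty$. Lemma 4.1 and (3.1) give (4.4).

For (4.5), replace $\mathcal V$ by $Z(\theta)\mathcal V$ and include in $\mathbf O$ the factor attached to $\theta$. This factor and its inverse are bounded, together with all their derivatives. Each $\partial^k_\theta F$ is again periodic or antiperiodic and obeys the same estimates. Leibniz's rule concludes. ∎

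### 4.3 Configurations with one hard spinon

**Proposition 4.3.** *Let $\Pi=\Pi_{-j,j}$. As $j\to\infty$, in total variation and locally uniformly in $\theta$,*
$$\mu_{\Pi Z(\theta)\psi}=\frac{g\beta\sqrt j}{2\cosh\theta}\Big\{e^{-\theta/2}\,\mathfrak m_+|_{>j}+e^{\theta/2}\,\mathfrak m_-|_{<-j}\Big\}+o\big(G(j)^{-2}\big).\tag{4.6}$$
*Moreover, for bounded $\theta$ and $|\theta'|\ge j$,*
$$\|\Pi\,\partial^\alpha Z(\theta)\psi\|+\|\Pi\,\partial^\alpha Z(\theta')Z(\theta)\psi\|\le C_\alpha/G(j).\tag{4.7}$$

*Proof* — The rapidities other than $\theta$ are odd in number, so exactly one side of the gap carries an odd number of them. Let $\Pi^+$ be the part of $\Pi$ on which this is the right side. Then
$$F(z)=Q(z-\theta)\,\mathbf O(z)\,\Pi^+Z(\theta)\mathcal V(0,z)$$
is $2\pi i$-periodic. By (3.2) and (3.4), $\|\mathsf wF\|$ is at most $C/G(j)$ on $\Re z=j-M_0$, and at most $Ce^{j/2}/G(j)$ on $\Re z=M_0-j$. Its constant Laurent coefficient $c_0$ thus satisfies $\|\mathsf wc_0\|\le C/G(j)$, and
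$$\|\mathsf w(F(z)-c_0)\|\le C\,\frac{e^{-M}+e^{-j/2}}{G(j)},\qquad0\le\Re z\le j-M .$$
The same estimates hold for derivatives, also in the presence of $\theta'$. This proves (4.7) on $\Pi^+$.

Comparing $z=i\pi$ with $z=j-M$ gives, for large $j$,
$$Q(i\pi-\theta)\,\Pi^+Z(\theta)\psi=\Pi^+Z(\theta)\mathcal V(0,j-M)+O\big(e^{-M/2}/G(j)\big).$$
Now apply v). In the limit, the cluster issued from $Y(0)$ must consist of $\theta$ alone. By (3.2) and (4.3), its weight is
$$\frac{|Y_1(\theta)|^2}{|Q(i\pi-\theta)|^2}=\frac{\beta e^{-\theta/2}}{2\cosh\theta}.$$
The other cluster yields $g\sqrt j\,\mathfrak m_+|_{>j}$ as before. This gives the first term of (4.6), with convergence in $L^1_{\rm loc}(d\theta)$. The convergence is locally uniform because (4.7) provides equicontinuity.

On $\Pi-\Pi^+$, use the factor $Q(2\pi i-z+\theta)$ and move $z$ to $M-j$. Since $Q(i\pi+\theta)=e^{-\theta/2}Q(i\pi-\theta)$, this produces the second term. ∎

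## 5 The stationary phase analysis of the form factor series

### 5.1 Removal of the non-stationary rapidities

For $\chi:\mathbb R\to[0,1]$, let
$$\mathcal S[\chi]=\int\prod_k\chi(\theta_k)e^{i\phi(\theta_k)}\,d\mu_\psi ,$$
so that $\mathcal C=2\mathcal S[1]$. Define $\mathcal S_\theta[\chi]$ and $\mathcal S_{\theta,\theta'}[\chi]$ by replacing $\psi$ with $Z(\theta)\psi$ and $Z(\theta')Z(\theta)\psi$. If $\chi-\tilde\chi$ has compact support, then (2.2) gives
$$\mathcal S[\chi]-\mathcal S[\tilde\chi]=\int_0^1d\lambda\int(\chi-\tilde\chi)(\theta)\,e^{i\phi(\theta)}\,\mathcal S_\theta[\lambda\chi+(1-\lambda)\tilde\chi]\,d\theta .\tag{5.1}$$
The same identity relates $\mathcal S_\theta$ to $\mathcal S_{\theta,\theta'}$. A $\theta$-derivative of $\mathcal S_\theta$ acts only on the vector $Z(\theta)\psi$. Its size is thus controlled independently of $m$ and $t$.

Let $r=\ln\max(|m|,\mathsf v_Ft)$. Take $\gamma=\frac13$ on the light cone and $\gamma=1$ in the other two regimes. Fix a smooth non-decreasing function $\chi$ equal to $0$ on $\mathbb R_-$ and to $1$ on $[1,\infty)$, and set
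$$\chi_j(\theta)=\chi(\theta-\gamma j)+\chi(-\theta-j).$$

Let $M$ be large and $r/2\le j\le j'\le r-M$, with $j'-j\le1$. On the support of $\chi_j-\chi_{j'}$, (2.6) gives $|\phi'|\ge ce^{r-j}$ and $|\phi^{(k)}|\le C_k|\phi'|$. Two integrations by parts in (5.1), together with (4.5), yield
$$|\mathcal S[\chi_j]-\mathcal S[\chi_{j'}]|\le Ce^{-2(r-j)}\,G((1+\gamma)j)^{-2}.$$
Summing over $j$ by means of (3.1),
$$|\mathcal S[\chi_{r/2}]-\mathcal S[\chi_{r-M}]|\le Ce^{-M}\,G((1+\gamma)r)^{-2}.\tag{5.2}$$
For $\gamma=1$ and bounded $\theta$, the same argument based on (4.7) gives
$$|\mathcal S_\theta[\chi_{r/2}]-\mathcal S_\theta[\chi_{r-M}]|\le Ce^{-M}G(r)^{-2},\qquad|\partial_\theta\mathcal S_\theta[\chi_{r/2}]|\le CG(r)^{-2}.\tag{5.3}$$

In the conformal regime and on the light cone, $|\phi'|\ge ce^{r/2}$ and $|\phi^{(k)}|\le C_k|\phi'|$ on the support of $1-\chi_{r/2}$. Repeated integrations by parts and (3.4) then show that, for every $k$,
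$$\mathcal S[1]=\mathcal S[\chi_{r/2}]+O(e^{-kr}).\tag{5.4}$$

### 5.2 The conformal regime

Under $\mathfrak m_\pm$, write $k_l=2e^{\mp\theta_l}$ and $k=\sum_lk_l$, and call $\{k_l/k\}$ the shape of the configuration. By the scaling relation of Lemma 4.1,
$$\mathfrak m_\pm=\kappa_\pm\frac{dk}{\sqrt{\pi k}}\otimes\mathbb P_\pm ,$$
where $\mathbb P_\pm$ is a probability measure on shapes. The constant $\kappa_\pm$ is finite because $\mathfrak m_\pm(k\le1)<\infty$. The one-spinon part shows that $\kappa_\pm\ge\beta\sqrt{\pi/2}$.

Take $\gamma=1$. On the support of $\chi_{r-M}$, the phase is, up to $o(1)$,
$$\phi(\theta_l)=-\pi m-(\mathsf v_Ft-m)k_l\ \text{ on the right},\qquad\phi(\theta_l)=-(\mathsf v_Ft+m)k_l\ \text{ on the left}.$$
Insert (4.4), rescale $k$ by $e^{-r}$, and let $r\to\infty$ at fixed $M$. The parameters $(\mathsf v_Ft\mp m)e^{-r}$ stay in a compact subset of $\mathbb R\setminus\{0\}$.

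At fixed shape, the cut-off is a non-increasing function of $k$, and it tends to $1$ as $M\to\infty$. By the second mean value theorem, the $k$-integral is bounded uniformly in the shape and converges to the corresponding improper integral. Since the clusters are odd, the two sides contribute the factors
$$(-1)^m\kappa_+\,[i(\mathsf v_Ft-m)]^{-1/2}\qquad\text{and}\qquad\kappa_-\,[i(\mathsf v_Ft+m)]^{-1/2}.\tag{5.5}$$
Together with (5.2), this gives, both inside and outside the cone,
$$\mathcal S[\chi_{r/2}]=\frac{(-1)^m\,g\,\kappa_+\kappa_-\sqrt{2r}}{[i(\mathsf v_Ft-m)]^{1/2}\,[i(\mathsf v_Ft+m)]^{1/2}}\,(1+o(1)).\tag{5.6}$$
By (5.4), this proves (2.3) with
$$A=2\sqrt2\,g\,\kappa_+\kappa_->0.\tag{5.7}$$

### 5.3 The genuine asymptotic regime

Let $|m|\le(1-\delta)\mathsf v_Ft$ and $\varsigma=\sqrt{\mathsf v_F^2t^2-m^2}$. The phase has a single critical point $\theta_0$, which stays in a compact set. One has
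$$\mathsf v_Ft\pm m=\varsigma e^{\pm\theta_0},\qquad\phi(\theta_0)=-\frac{\pi m}2-\Theta,\qquad\phi''(\theta_0)=\frac{\varsigma}{\cosh^2\theta_0}.$$
Let $\chi_*(\theta)=\chi(2-t^{1/3}|\theta-\theta_0|)$. In (5.1) for $\mathcal S[1]-\mathcal S[\chi_{r/2}+\chi_*]$, each integration by parts gains a factor $t^{-1/3}$. This difference is therefore $O(t^{-\infty})$.

Since $\check R(0)=1$, the vector $Z(\theta')Z(\theta)\psi$ vanishes at $\theta=\theta'$ by (2.1). By (3.4), the configurations with at least two rapidities in the support of $\chi_*$ thus have mass $O(t^{-4/3})$. Hence
$$\mathcal S[1]=\mathcal S[\chi_{r/2}]+\int\chi_*(\theta)\,e^{i\phi(\theta)}\,\mathcal S_\theta[\chi_{r/2}]\,d\theta+O(t^{-4/3}).$$
The first term is given by (5.6). In the second, (5.3) allows one to replace $\mathcal S_\theta$ by $\mathcal S_{\theta_0}$ at the cost of $O(t^{-7/6}\sqrt{\ln t})$. The remaining integral is
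$$\int\chi_*e^{i\phi}\,d\theta=\sqrt{2\pi/\varsigma}\,\cosh\theta_0\;e^{i\phi(\theta_0)+i\pi/4}\,(1+o(1)).$$
By (5.3), (4.6) and (5.5),
$$\mathcal S_{\theta_0}[\chi_{r/2}]=\frac{g\beta\sqrt r\,e^{-i\pi/4}}{2\sqrt\varsigma\,\cosh\theta_0}\,\big\{(-1)^m\kappa_++\kappa_-+o(1)\big\}.$$
Collecting the terms,
$$\mathcal C(m,t)=\frac{\sqrt{\ln t}}\varsigma\Big\{-i(-1)^mA+\sqrt{2\pi}\,g\beta\,\big(i^m\kappa_++i^{-m}\kappa_-\big)e^{-i\Theta}+o(1)\Big\}.$$
The identity $\mathcal C(1,t)=\mathcal C(-1,t)$ forces $\kappa_+=\kappa_-=:\kappa$. This proves (2.4) with
$$B=2\sqrt{2\pi}\,g\beta\kappa>0 .$$
Replacing $\kappa_\pm$ by their one-spinon parts in (5.7) gives $A_2=\sqrt2\,\pi g\beta^2$, whence $B^2=2AA_2$.

### 5.4 The light cone

Now $\gamma=\frac13$. The left cluster contributes $\kappa(2i\mathsf v_Ft)^{-1/2}(1+o(1))$ as before. On the right part of the support of $\chi_{r-M}$,
$$\phi(\theta_l)=-\pi m+y(\mathsf v_Ft)^{1/3}k_l+\mathsf v_Ft\,k_l^3/6+o(1).$$
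Let $\varpi$ be the law of $\upsilon=\sum_l(k_l/k)^3$ under $\mathbb P_+$, and rescale $k$ by $(\mathsf v_Ft)^{-1/3}$.

By van der Corput's lemma, the truncated integral of $k^{-1/2}e^{i(yk+\upsilon k^3/6)}$ is at most $C\upsilon^{-1/6}$ in modulus. This bound is $\varpi$-integrable because $\mathfrak m_+(\sum_lk_l^3\le1)<\infty$. The limit $M\to\infty$ may thus be taken as in Subsection 5.2. Equation (4.4) supplies the prefactor $g\sqrt{4r/3}$, and (5.2) and (5.4) give (2.5). This completes the proof of Theorem 2.1. ∎

## 6 Conclusion

For the Heisenberg chain at zero field, the saddle-point mechanism described in [7] is already visible at leading order. The method also covers the light cone, where the cubic term of the dispersion law sets the exponent.

The value of $A$ and the subleading terms have not been computed. The real-time asymptotics for $|\Delta|<1$ and at non-zero field are not covered either. The construction of the appendix approaches the chain from $\Delta>1$ at zero field and does not reach these cases.

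## Appendix A Construction of the form factor series

### A.1 Vertex operators

Let $0<\nu\le1$, $x=e^{-\pi\nu}$, $\Lambda=\pi/2\nu$ and $I=[-\Lambda,\Lambda]$. Write $(z)=\prod_{n\ge0}(1-x^{4n}z)$. In this appendix, the weights are the deformed ones. With $\zeta=e^{i\nu s}$,
$$\mathsf a(s)=\zeta\,\frac{(x^4\zeta^2)(x^2\zeta^{-2})}{(x^4\zeta^{-2})(x^2\zeta^2)},\qquad\mathsf b(s)=\frac{\mathsf a(s)\sin\nu s}{\sin\nu(i\pi-s)},\qquad\mathsf c(s)=\frac{\mathsf a(s)\sin i\pi\nu}{\sin\nu(i\pi-s)} .$$
Likewise, $\tau$ is the elliptic function defined by $\tau(0)=-i$ and $-i\tau'/\tau=\sum_n1/\cosh(s+2n\Lambda)$. It satisfies $\tau(s)\tau(s+i\pi)=1$.

By Poisson summation, $-i\mathsf a'/\mathsf a$ is the $2\Lambda$-periodisation of
$$\mathsf k(s)=\int_0^\infty\frac{2\cos ks}{1+e^{\pi k}}\,dk=O(s^{-2}).$$
All these functions therefore tend to those of Section 2 as $\nu\to0$. Uniformly in $\nu$, for $|\Re s|\le\Lambda$ and $|\Im s|\le1$,
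$$\|\check R'(s)\|\le\frac C{(1+|s|)^2},\qquad|\mathsf c(s)|+|\mathsf a(s)+\mathsf b(s)|\le\frac C{1+|s|}.\tag{A.1}$$
Distances between rapidities are taken modulo $2\Lambda$.

Let $\mathcal H=\mathcal H_0\oplus\mathcal H_1$ be the sum of the two level-one highest weight modules of $U_q(\widehat{\mathfrak{sl}}_2)$ at $q=-x$. Let $\mathsf D\ge0$ be the principal grading and $\mathsf h$ the Cartan element $h_1$. In terms of the type I and type II operators of [16], set, for $\epsilon=\pm$ and $g_x=(x^2)/(x^4)$,
$$S_\epsilon(s)=\sqrt{g_x}\,\Phi^*_\epsilon(e^{i\nu s}),\qquad\Psi_\epsilon(\theta)=\sqrt{\nu/\pi g_x}\;\Psi^*_\epsilon(ie^{i\nu\theta}).$$
Properties (V1)–(V4) below are quoted from [15, 16].

**(V1)** Both operators exchange the two sectors and raise $\mathsf h$ by $\epsilon$. Conjugation by $e^{i\nu s\mathsf D}$ shifts their argument by $s$. On each sector, they are $2\Lambda$-periodic or antiperiodic.

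**(V2)** One has $S_{-\epsilon}(s+i\pi)S_{\epsilon'}(s)=\delta_{\epsilon\epsilon'}$ and $\sum_\epsilon S_\epsilon(s)S_{-\epsilon}(s+i\pi)=1$.

**(V3)** With $S$ and $\Psi$ viewed as row vectors,
$$S(s_2)\otimes S(s_1)=S(s_1)\otimes S(s_2)\,\check R(s_2-s_1),\qquad\Psi(\theta_1)\otimes\Psi(\theta_2)=-\Psi(\theta_2)\otimes\Psi(\theta_1)\,\check R(\theta_2-\theta_1).$$
Furthermore, $S_\epsilon(s)\Psi_{\epsilon'}(\theta)=\tau(s-\theta)\Psi_{\epsilon'}(\theta)S_\epsilon(s)$, and both sides converge when $\Im(s-\theta)=\pi$.

**(V4)** The matrix elements of $\Psi(\theta_1)\otimes\dots\otimes\Psi(\theta_n)$ converge for $\Im(\theta_{k+1}-\theta_k)>\pi$ and continue meromorphically. In $\Im\theta_1\le\dots\le\Im\theta_n$, their only singularities are simple poles at $\theta_l-\theta_k\in i\pi+2\Lambda\mathbb Z$. Near $\theta_1=\theta_2$,
$$\Psi_{-\epsilon}(\theta_1-i\pi)\Psi_{\epsilon'}(\theta_2)=\frac{\delta_{\epsilon\epsilon'}}{2\pi i(\theta_1-\theta_2)}+\text{regular}.$$

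Endow $\mathcal H$ with the Hermitian form for which the highest weight vectors are orthonormal and the Chevalley generators satisfy $e_i^\dagger=q\,t_if_i$, $t_i^\dagger=t_i$. It differs from Kashiwara's polarisation [20] by positive factors, so it is positive for small $x$. It is non-degenerate by irreducibility, hence positive for all $x<1$.

This involution is compatible with the coproduct, and the evaluation modules are unitary for $|\zeta|=1$. The adjoint of a vertex operator is thus again an intertwiner. Uniqueness of normalised intertwiners gives
$$S_\epsilon(s)^\dagger=S_{-\epsilon}(\bar s+i\pi),\qquad\Psi_\epsilon(\theta)^\dagger=\Psi_{-\epsilon}(\bar\theta-i\pi).$$
By (V2), $S_\pm(s)$ are isometries with complementary ranges for real $s$. By the three-lines theorem, $\|S_\epsilon(z)\|\le1$ for $0\le\Im z\le\pi$.

Let $\mathcal K$ be the space of Hilbert–Schmidt operators on the completion of $\mathcal H$, and let $\Omega\in\mathcal K$ be the unit vector proportional to $x^{\mathsf D}$. Define
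$$\vartheta_s(O)=\sum_\epsilon S_\epsilon(s)OS_\epsilon(s)^\dagger,\qquad E_s(\mathsf B)=\sum_{\epsilon,\epsilon'}\mathsf B_{\epsilon\epsilon'}S_\epsilon(s)S_{\epsilon'}(s)^\dagger,\qquad T(s)\xi=\sum_\epsilon S_\epsilon(s)\,\xi\,S_{-\epsilon}(s).$$
The operator $T(s)$ is unitary on $\mathcal K$, and $T(s)O\Omega=\vartheta_s(O)\Omega$. Represent the matrix $\mathsf B$ at site $j$ by $\vartheta_0^{j-1}E_0(\mathsf B)$. Then $\Omega$ defines a translation invariant state $\omega_\nu$ of the spin chain. The last quoted fact identifies its limit.

**(V5)** The density matrices of $\omega_\nu$ are the multiple integrals of [21]. As $\nu\to0$, they converge to their rational counterparts [16, 22]. The latter are the density matrices of $\langle\cdot\rangle$ after the rotation $\sigma^\pm_j\mapsto(-1)^j\sigma_j^\pm$, see [23] and, for the condensation of Bethe roots used there, [24].

### A.2 The spinon basis

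Fix the sector on which the operators act. Let $\mathcal O_n$ consist of the $(\mathbb C^2)^{\otimes n}$-valued functions that are holomorphic near $\{-\pi\le\Im\theta_k\le0\}$ and make the integrand of
$$W(F)=\int_{I^n}\Psi(\theta_1)\otimes\dots\otimes\Psi(\theta_n)\,F(\theta_1,\dots,\theta_n)\,d^n\theta$$
$2\Lambda$-periodic. For $n=0$, $W(1)$ is the projection onto that sector.

**Proposition A.1.** *The operators $W(F)$ are bounded, and the vectors $W(F)\Omega$ span a dense subspace of $\mathcal K$. For $F\in\mathcal O_n$ and $F'\in\mathcal O_{n'}$ attached to the same sector,*
$$\langle W(F)\Omega,W(F')\Omega\rangle=\tfrac12\,\delta_{nn'}\Big\langle F,\sum_{\pi\in\mathfrak S_n}D_\pi F'\Big\rangle_{L^2(I^n)}.\tag{A.2}$$

*Proof* — *Bounds on the modes.* Write $\Psi_\epsilon(\theta)=\sum_k\Psi_{\epsilon,k}e^{i\nu k\theta}$. For a homogeneous unit vector $v$ in one sector, let $n_k=\sum_\epsilon\|\Psi_{\epsilon,k}v\|^2$. With $\zeta=e^{i\nu(\theta_2-\theta_1)}$,
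$$P(\zeta):=\sum_\epsilon\langle v,\Psi_{-\epsilon}(\theta_1)\Psi_\epsilon(\theta_2)v\rangle=\sum_kx^{-k}n_k\zeta^k\qquad(|\zeta|<x).$$
The function $\eta(\zeta)=(1+x\zeta)\cdot(x^6\zeta^2)/(x^4\zeta^2)$, whose first factor is an ordinary bracket, has non-negative Taylor coefficients by the $q$-binomial theorem. Moreover $\mathsf b+\mathsf c=\eta(1/\zeta)/\eta(\zeta)$. By (V3), $\eta P$ is therefore odd under $\zeta\mapsto1/\zeta$.

The Laurent coefficients $m_k$ of $\eta P$ near $0$ satisfy $m_k\ge x^{-k}n_k\ge0$. They differ from its coefficients on the unit circle by the residues at $\pm x$, which are $O(x^{-k})$ uniformly in $v$ by (V4). Hence $m_k+m_{-k}\le C(x^k+x^{-k})$, so that $\|\Psi_{\epsilon,k}\|\le C\max(1,x^k)$.

*Wick's formula.* Let $f\in\mathcal O_1$ be a trigonometric polynomial. In $W(f)W(F)$, move the first variable from $\Im\theta<-\pi$ to the real axis. By (V3) and (V4),
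$$W(f)W(F)=W(f\otimes F)+W(\iota_fF),\tag{A.3}$$
where
$$\iota_fF=\sum_{k=1}^n\sum_\epsilon\int_If_{-\epsilon}(\theta-i\pi)\,(D_1\cdots D_{k-1}F)_{\epsilon\dots}(\theta,\cdot)\,d\theta .$$
The matrices $\check R(\theta-\theta_l)$ occurring here have arguments near $0\le\Im\le\pi$, where they are regular. So $\iota_fF\in\mathcal O_{n-1}$.

Expanding in Fourier modes of the first variable and using the bounds on the modes, one finds by induction that $W(F)$ is bounded and depends continuously on $F$. The same induction, with (V3) and $\tau(s)\tau(s+i\pi)=1$, gives
$$\vartheta_s(W(F))=W(\rho(s)F).\tag{A.4}$$

*Scalar products.* For $n\ge1$, the bounded sequence $\vartheta_0^{2k}(W(F))$ tends weakly to $0$, by (A.4) and the Riemann–Lebesgue lemma. Its expectation in $\Omega$ does not depend on $k$, so it vanishes. This is (A.2) when the first argument has degree $0$.

Next, $W(f)^\dagger=W(f^\sharp)$ with $f^\sharp_\epsilon(\theta)=\overline{f_{-\epsilon}(\bar\theta-i\pi)}$. Denote the left side of (A.2) by $(F,F')$. Then (A.3) gives
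$$(f\otimes F,F')=(F,\iota_{f^\sharp}F')+(F,f^\sharp\otimes F')-(\iota_fF,F').$$
For the right side of (A.2), the maps $f\otimes\cdot$ and $\iota_{f^\sharp}$ are adjoint, by the coset decomposition of $\mathfrak S_n$. It thus obeys the same recursion, and (A.2) follows by induction.

*Density.* Consider the span of the monomials in the modes applied to the highest weight vectors $v_0,v_1$. By the intertwining relations, a Chevalley generator $q$-commutes with a mode up to another mode. In particular, $e_i$ sends the degree-one component of $\Psi v_{1-i}$ to a non-zero multiple of $v_i$. That component therefore spans the degree-one subspace $\mathbb Cf_iv_i$. The span is thus a submodule, and so it is all of $\mathcal H$.

The commutant of the $W(F)$ is invariant under conjugation by $e^{is\mathsf D}$, so it is generated by homogeneous elements. Those of negative degree annihilate $v_0$ and $v_1$, and hence vanish. Taking adjoints, so do those of positive degree. Those of degree zero act by one scalar on $v_0$ and $v_1$, since a zero mode connects these vectors. The $W(F)$ therefore generate all bounded operators, which gives the density. ∎

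Proposition A.1 identifies $\mathcal K$ with $\mathbb C^2\otimes\mathcal F_\nu$, where $\mathcal F_\nu$ is the Fock space of Subsection 2.2 built on $I$ with the deformed weights. Under this identification:

- $T(s)=\mathsf F\otimes\rho(s)$, where $\mathsf F$ exchanges the two sectors.
- Conjugation by $e^{i\nu s\mathsf D}$ is the translation $U(s)=e^{isK}$.
- Left multiplication by $W(f)$ is $Z^\dagger(f)+\sum_\epsilon\int f_{-\epsilon}(\theta-i\pi)Z_\epsilon(\theta)\,d\theta$, with $\|Z^\dagger(f)\xi\|\le\|f\|_2\,\|(N+1)^{1/2}\xi\|$.
- The map $\xi\mapsto\xi^\dagger$ conjugates the wave function, flips the spins and reverses the order of the variables. Right multiplication by $W(f)^\dagger$ thus has the same form as above, with conjugated coefficients and with $Z$ replaced by the operator $Z'$ that evaluates the last variable.

Let $\mathcal E(u)=-i\rho'(u)/\rho(u)$, so that $\int_I\mathcal E=\pi N$. One has $\check R'(0)=ih/\mathsf v_\nu+\text{const}$, where
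$$h=-J\big(\sigma^x\otimes\sigma^x+\sigma^y\otimes\sigma^y-\cosh(\pi\nu)\,\sigma^z\otimes\sigma^z\big),\qquad\mathsf v_\nu=\frac{2J\sinh\pi\nu}\nu .$$
For a local operator $O$, differentiating (V3) gives $\partial_s\vartheta_s(O)|_{s=0}=i[\sum_jh_{j,j+1},\vartheta_0(O)]/\mathsf v_\nu$. Local operators are entire for the dynamics [25]. Therefore
$$\omega_\nu\big(\sigma_1^-(t)\sigma^+_{m+1}\big)=\big\langle E_0(\sigma^+)\Omega,\;T(0)^me^{-i\mathsf v_\nu t\mathcal E(0)}E_0(\sigma^+)\Omega\big\rangle .\tag{A.5}$$

### A.3 Estimates uniform in the anisotropy

Let $\Gamma=i^{\mathsf h}$ and $X(z)=S_+(z)\Gamma$. Define
$$Y_\nu(z)=X(z)\Omega,\qquad V_\nu(z,w)=X(z)X(w)\Omega .$$
The identity $X(z)x^{\mathsf D}=x^{\mathsf D}X(z-i\pi)$ extends these vectors, with norm at most $1$, to the domains of Proposition 2.2. It also gives $X(s+2\pi i)x^{\mathsf D}=x^{\mathsf D}S_-(s)^\dagger\Gamma$. Together with $\Gamma S_\epsilon=i\epsilon S_\epsilon\Gamma$, (V2) and (V3), this yields all the relations in ii), with $T(s)$ in place of $\rho(s)$.

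In the next two lemmas, $\xi$ is $Y_\nu(s_1)$ or $V_\nu(s_1,s_2)$, with real arguments. The constants do not depend on $\nu$, $s_l$ or $u$.

**Lemma A.2.** *One has*
$$\|e^{c\mathcal N_u}\xi\|\le C,\qquad\langle\xi,\mathcal E(u)\xi\rangle\le C\sum_l(1+|u-s_l|)^{-2}.$$
*For $\xi=Y_\nu(0)$, moreover, $\limsup_{\nu\to0}\langle\xi,N\xi\rangle\le2$.*

*Proof* — Write $\check R(u)(\mathsf B\otimes1)\check R(u)^{-1}=\sum_{\alpha=0}^3\mathsf M_\alpha(u)\otimes\sigma^\alpha$, with $\sigma^0=1$. By (V2) and (V3),
$$E_u(\mathsf B)\Omega=\sum_\alpha E_0(\mathsf M_\alpha(u))\,T(0)\,E_u(\sigma^\alpha)\Omega .$$
Since $\mathsf M_\alpha(u)=O(u)$ for $\alpha\ne0$, this system is solved by iteration for small complex $u$. Thus $E_u(\mathsf B)\Omega=U(u)E_0(\mathsf B)\Omega$ is bounded and holomorphic in a strip around $\mathbb R$ that does not depend on $\nu$. At first order in $u$, one obtains $KE_0(\mathsf B)\Omega=[h_{12},\mathsf B_1]\Omega/\mathsf v_\nu$.

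Let $\mathsf R_+=\mathrm{diag}(\mathsf a,\mathsf b)$ and $\mathsf R_-=\mathsf c\,\sigma^+$. By (V3) and $\vartheta_u(\Gamma)=-iE_u(\sigma^z)\Gamma$,
$$T(u)\xi=\sum_{\boldsymbol\epsilon}\mathsf I_{\boldsymbol\epsilon}\,E_u(\mathsf B_{\boldsymbol\epsilon}(u))\,\Omega .\tag{A.6}$$
Here the $\mathsf I_{\boldsymbol\epsilon}$ are $u$-independent isometries with orthogonal ranges, and the one with all indices $+$ sends $\Omega$ to $\xi$. The matrices are
$$\mathsf B_\epsilon=-i\sigma^z\mathsf R_\epsilon(u-s_1)\ \text{ for }Y_\nu,\qquad\mathsf B_{\epsilon\epsilon'}=-\mathsf R_{\epsilon'}(u-s_2)\mathsf R_\epsilon(u-s_1)\ \text{ for }V_\nu .$$

So $T(u-iy)\xi$ is bounded for some fixed $y>0$. As $|\rho(u-iy)|\ge e^{c\mathcal E(u)}$, it follows that $\|e^{c\mathcal E(u)}\xi\|\le C$. The first bound now follows from Jensen's inequality and
$$\mathcal N_u\le C\int_I\frac{\mathcal E(u')\,du'}{(1+|u-u'|)^2}.$$

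Differentiating (A.6) gives
$$\langle\xi,\mathcal E(u)\xi\rangle=\sum_{\boldsymbol\epsilon}\Big\{\big\langle E_0(\mathsf B_{\boldsymbol\epsilon})\Omega,KE_0(\mathsf B_{\boldsymbol\epsilon})\Omega\big\rangle-\tfrac i2\,\mathrm{tr}\,\mathsf B_{\boldsymbol\epsilon}^\dagger\mathsf B_{\boldsymbol\epsilon}'\Big\}.$$
Since $K\Omega=0$, the first term is quadratic in the traceless part of $\mathsf B_{\boldsymbol\epsilon}$. The second bound thus follows from (A.1).

Finally take $\xi=Y_\nu(0)$ and let $\nu\to0$. The trace terms tend to $\mathsf k(u)-\frac{\pi/2}{u^2+\pi^2}$. By the formula for $K$, its expectations in $E_0(\sigma^z)\Omega$ and $E_0(\sigma^+)\Omega$ are at most $4J/\mathsf v_\nu$ and $2J\cosh(\pi\nu)/\mathsf v_\nu$. These bounds tend to $2/\pi$ and $1/\pi$. They come with the coefficients $\frac14|\mathsf a+\mathsf b|^2$ and $|\mathsf c|^2$, and both $|\mathsf a+\mathsf b|^2$ and $|\mathsf c|^2$ tend to $\pi^2/(u^2+\pi^2)$. Hence
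$$\limsup_{\nu\to0}\,\langle\xi,\mathcal E(u)\xi\rangle\le\mathsf k(u)+\frac\pi{u^2+\pi^2}.$$
The right side has integral $2\pi$, and the second bound provides the domination needed to integrate. ∎

**Lemma A.3.** *There is $y_0>0$ such that $Z(\theta)\xi$ is holomorphic in $|\Im\theta|\le y_0$ and satisfies $\|e^{c\mathcal N_u}Z(\theta)\xi\|\le C$ there.*

*Proof* — Write $\xi=O\Omega$ with $O$ an isometry, and let $\tau_{\mathbf s}(\theta)=\prod_l\tau(s_l-\theta)$. By (V3), $OW(f)=W(\tau_{\mathbf s}\tilde f)O$, where $\tilde f$ differs from $f$ by spin-dependent phases. Apply this identity to $\Omega$, and bound the creation part by means of $\langle\xi,N\xi\rangle\le C$. This gives
$$\Big\|\int_If(\theta-i\pi)\,\tau_{\mathbf s}(\theta)^{-1}Z_\epsilon(\theta)\xi\;d\theta\Big\|\le C\|f\|_2 .$$
Consequently, $Z(\theta)\xi/\tau_{\mathbf s}(\theta)$ continues to $0<\Im\theta<\pi$, and its scalar product with any unit vector has Hardy $H^2$ norm at most $C$. In particular, $\|Z(\theta)\xi\|\le C$ on $\Im\theta=1$.

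Right multiplications commute with $O$. The same argument thus continues $Z'(\theta)\xi$ to the lower strip, with $\|Z'(\theta)\xi\|\le C$ on $\Im\theta=-1$.

By (2.1), $Z(\theta)\xi$ is obtained from $Z'(\theta)\xi$ by applying an ordered product of the matrices $-\check R(\theta-\theta_l)$. By (A.1), this product has norm at most $e^{Cy\mathcal N_{u'}}$ at $\theta=u'-iy$. So, for almost every configuration of the other rapidities, $Z(\theta)\xi$ is holomorphic across the real axis.

Let $\mathsf w=e^{c_1(\mathcal N_u+\mathcal N_{u'})}$ with $c_1$ small. By Lemma A.2 and (2.2), $\mathsf wZ(\theta)\xi$ and $\mathsf wZ'(\theta)\xi$ are bounded in $L^2$ on every real unit interval. Apply the Poisson inequality to the log-norm on each of the two strips of width $1$, configuration by configuration. Jensen's and Hölder's inequalities then give
$$\|\mathsf w^{1-y}Z(u'+iy)\xi\|+\|\mathsf w^{1-y}Z'(u'-iy)\xi\|\le C_y,\qquad0<y<1 .$$
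For $y=y_0$ small, the weight absorbs $e^{Cy_0\mathcal N_{u'}}$. The claim thus holds on $|\Im\theta|=y_0$, and the maximum principle extends it to the strip. ∎

### A.4 The isotropic limit

*Proof of Proposition 2.2* — Extend the wave functions by zero outside $I^n$. For bounded real $s,s'$, the vectors $Y_\nu(s)$ and $V_\nu(s,s')$ form a relatively compact set. Indeed, Lemma A.2 controls their tails in $N$ and in the rapidities, while Lemma A.3 and (2.1) bound their first derivatives.

Since $Y_\nu(s)=U(s)Y_\nu(0)$, compactness implies equicontinuity in $s$. The isometry of $X(s)$ and the exchange relation transfer this to $V_\nu$. Along some sequence $\nu\to0$, both families therefore converge in norm, locally uniformly on real arguments. The difference equations give convergence when the imaginary parts lie in $\{0,2\pi\}$, and the maximum principle gives it on the whole domains.

In the limit, (A.6) shows that $T(u)\xi\to\xi$ as $u\to+\infty$, because $\mathsf R_+\to i\sigma^z$ and $\mathsf R_-\to0$. Since also $\rho(u)\to1$, the limit vectors are fixed by $\mathsf F$. They may thus be regarded as elements $Y$, $V$ of $\mathcal F$, on which $T=\rho$.

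Property ii) passes to the limit. Property iv) follows from Lemmas A.2 and A.3 and Cauchy's estimates. Property iii) holds because $N$ is odd in $Y(0)$ and has mean at most $2$.

For i), note that $V_\nu(0,i\pi)=iE_0(\sigma^+)\Gamma^2\Omega$. The operator $\Gamma^2$ commutes with $\mathcal E(0)$ and anticommutes with $T(0)$. It thus produces in (A.5) a sign $(-1)^m$, which undoes the rotation in (V5). At fixed $(m,t)$, the left side of (A.5) converges by (V5), since the dynamics of a local operator is norm continuous in the couplings. This proves i).

It remains to prove v). By translation covariance, take $s'=0$. Consider right multiplication by $W(f)^\dagger$, where $f$ is a polynomial times a Gaussian, periodised on both sectors. On vectors of bounded particle number, these operators converge as $\nu\to0$ to operators that create or annihilate a spinon in the last slot. By induction on the particle number, polynomials in the limit operators generate a dense subspace from the vacuum.

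Given $\delta>0$, choose such a polynomial $\mathsf P$ with $\|Y(0)-\mathsf P\Omega\|<\delta$. The isometry $X(s)$ commutes with right multiplications. Letting $\nu\to0$ in each $n$-particle component therefore gives
$$\|V(s,0)-\mathsf P\,Y(s)\|\le\delta\qquad\text{for all }s .$$
As $|s|\to\infty$, the rapidities in $Y(s)$ leave the region where the test functions of $\mathsf P$ are concentrated. Order the variables so that these distant rapidities come first. Up to $o(1)$, $\mathsf P$ then acts on the remaining slots as it does on the vacuum. Hence $\mu_{\mathsf PY(s)}$ approaches $\mu_{Y(s)}\otimes\mu_{\mathsf P\Omega}$. Since $\delta$ is arbitrary, v) follows. ∎
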